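\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\guess}{guess}
\newcommand{\seq}[2]{\langle #1 : #2 \rangle}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\rest}{\upharpoonright}
\newcommand{\trl}{\trianglelefteq}
\newcommand{\concat}{{}^\smallfrown{}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bG}{\mathbf G}

\begin{document}

\title[Computing Generics]{Computing Generics at Singular Cardinals and the Minimal $\alpha$-Degree Problem}
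\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in $L$ every non-recursive subset of $\aleph_\omega$ computes a generic set, in the sense of $\alpha$-recursion theory. The same is true at every cardinal that is not $\Sigma_2$-admissible. Hence these cardinals have no minimal $\alpha$-degree at all. On the other hand, once a real is added to $L$ by a variant of Miller forcing, every admissible ordinal has a minimal $\alpha$-degree. So the existence of minimal $\alpha$-degrees for all admissible $\alpha$ is independent of {\sf ZFC}.
\end{abstract}

\maketitle

\section{Introduction}

Perfect trees are the standard means of producing minimal objects. Spector \cite{Spector} used them to build a minimal Turing degree, Sacks \cite{Sacks71} used them to add a minimal real, and Kanamori \cite{Kanamori} developed Sacks forcing at regular uncountable cardinals. The \emph{minimal $\alpha$-degree problem} asks whether Spector's theorem holds at every admissible ordinal: is there, for each admissible $\alpha$, a subset of $\alpha$ of minimal $\alpha$-degree (see Definition~\ref{reducibility})? The problem dates from the early 1970s. The obstacle to Spector's method is that the indices of a short sequence of trees may be cofinal in $\alpha$.

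MacIntyre \cite{MacIntyre} gave a positive answer for countable $\alpha$, and Shore \cite{Shore72} gave one for $\Sigma_2$-admissible $\alpha$. Maass \cite{Maass} weakened Shore's hypothesis to the condition that the $\Sigma_2$-cofinality of $\alpha$ is at least its $\Sigma_2$-projectum. At the cardinals of $L$ the two hypotheses coincide.

The first cardinal not covered is $\aleph_\omega^L$, and it became the test case. Chong \cite{Chong} isolated conditions that a construction of a minimal $\aleph_\omega^L$-degree below $0'$ would have to meet. Friedman \cite{Friedman} proved that in $L$ the $\aleph_{\omega_1}$-degrees above $0'$ are well-ordered, and Yang \cite{Yang} obtained minimal covers at certain limits of measurable cardinals. These last two results do not concern the bottom of the degree structure.

We prove that in $L$ the answer is negative, and that $\aleph_\omega$ is a counterexample. The reason is that every non-recursive set computes a generic set (see Definition~\ref{generic}).

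\begin{theorem}\label{main1}
Let $\alpha$ be a cardinal that is not $\Sigma_2$-admissible, and assume that every bounded subset of $\alpha$ is constructible. If $A\subseteq\alpha$ is not $\alpha$-recursive, then there is a generic $B\subseteq\alpha$ with $B\leq_\alpha A$.
\end{theorem}

\begin{theorem}\label{main2}
Under the hypotheses of Theorem~\ref{main1}, no subset of $\alpha$ has minimal $\alpha$-degree. In particular, if $V=L$, then there is no minimal $\aleph_\omega$-degree and no minimal $\aleph_{\omega_1}$-degree.
\end{theorem}

No bound on the complexity of $A$ is assumed. For the second sentence of Theorem~\ref{main2}, note that under $V=L$ the increasing enumeration of the infinite cardinals below a cardinal $\alpha$ is $\Sigma_2$ over $L_\alpha$. So $\aleph_\lambda$ is not $\Sigma_2$-admissible when $\lambda<\aleph_\lambda$ is a limit ordinal.

The positive results that we use are these.

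\begin{theorem}[MacIntyre \cite{MacIntyre}, Shore \cite{Shore72}]\label{known}
Let $\alpha$ be admissible. There is a subset of $\alpha$ of minimal $\alpha$-degree if
\begin{enumerate}
\item[(1)] $\alpha$ is countable, or
\item[(2)] $\alpha$ is $\Sigma_2$-admissible.
\end{enumerate}
\end{theorem}

Theorem~\ref{main2} shows that at cardinals Shore's hypothesis is exactly the right one.

\begin{corollary}\label{cor1}
Assume $V=L$ and let $\alpha$ be an infinite cardinal. There is a minimal $\alpha$-degree if and only if $\alpha$ is $\Sigma_2$-admissible.
\end{corollary}

Our last theorem shows that some assumption on the universe is needed for a counterexample.

\begin{theorem}\label{main3}
There is a tree forcing $\bQ\in L$ with the following property. If there is a $\bQ$-generic filter over $L$, then there is one set $A\subseteq\omega$ that has minimal $\alpha$-degree for every admissible $\alpha\geq\omega_1^L$.
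\end{theorem}

The ordinals below $\omega_1^L$ are covered by Theorem~\ref{known}(1). Comparing $L$ with its extension by $\bQ$, we obtain the solution of the problem.

\begin{corollary}\label{cor2}
If {\sf ZFC} is consistent, then the statement ``for every admissible $\alpha$ there is a minimal $\alpha$-degree'' is independent of {\sf ZFC}. It is false in $L$, and it is true if $\omega_2^L$ is countable.
\end{corollary}

The plan of the proof of Theorem~\ref{main1} resembles that of a proof by Mildenberger and Shelah \cite[Section 6]{MS}. They show that the branch added by higher Sacks forcing codes a diamond sequence. In place of one increasing sequence of conditions they build a whole tree of conditions $p_\varrho$ along a short cofinal sequence, and only at the end a Bernstein lemma singles out a branch $\varrho$ that works. We build such a tree of Cohen conditions, of height $\cf(\alpha)$, recursively in $A$. At a singular cardinal the branch that is chosen at the end is an element of $L_\alpha$, and so the reduction may use it as a parameter. The Bernstein lemma itself is not used here. Its place is taken by a selection lemma (Lemma~\ref{selection}), which is proved by condensation.

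We draw on some classical ideas. Requirements are treated in blocks as in Shore \cite{Shore75}. Using the non-recursiveness of an oracle to get past a $\Sigma_1$ question is in the spirit of Posner and Robinson \cite{PR}. The proof of Lemma~\ref{hull} combines the usual diagonal argument for master codes with a least-parameter argument of the kind familiar from \cite{DJ}. The proof of Theorem~\ref{main3} adapts Miller's proof \cite{Miller} that rational perfect set forcing adds a minimal real.

We do not determine which of the admissible non-cardinals have a minimal degree in $L$.

\subsection*{Organisation of the paper}
Section~\ref{S2} collects definitions and standard facts, and derives Theorem~\ref{main2} from Theorem~\ref{main1}. In Section~\ref{S3} we prove Theorem~\ref{main1} for oracles that destroy admissibility. Section~\ref{S4} contains the selection lemma. In Section~\ref{S5} we prove Theorem~\ref{main1} for the remaining oracles. Theorem~\ref{main3} is proved in Section~\ref{S6}.

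\section{Background}\label{S2}

Our general references are \cite{Sacks90} and \cite{CF} for $\alpha$-recursion theory, and \cite{Devlin} for the constructible hierarchy.

\subsection{Admissibility and Reducibility}

Let $\alpha$ be admissible. A set is \emph{$\alpha$-finite} if it is an element of $L_\alpha$. It is \emph{$\alpha$-r.e.} if it is $\Sigma_1$ over $L_\alpha$, and \emph{$\alpha$-recursive} if it is $\Delta_1$ over $L_\alpha$. Parameters are allowed unless we say otherwise. The ordinal $\alpha$ is \emph{$\Sigma_2$-admissible} if no function that is $\Sigma_2$ over $L_\alpha$ maps an ordinal below $\alpha$ cofinally into $\alpha$. We identify a subset of $\alpha$ with its characteristic function.

\begin{definition}\label{reducibility}
Let $A,B\subseteq\alpha$.
\begin{enumerate}
\item[(1)] $B\leq_\alpha A$ means that there is an $\alpha$-r.e.\ set $\Phi$ such that for all $\alpha$-finite $K\subseteq\alpha$ and $v<2$ the following holds: $B$ is constantly $v$ on $K$ if and only if there is $(K,v,J_0,J_1)\in\Phi$ such that $A$ is constantly $0$ on $J_0$ and constantly $1$ on $J_1$.
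\item[(2)] $A$ has \emph{minimal $\alpha$-degree} if $A$ is not $\alpha$-recursive and every $B\leq_\alpha A$ is $\alpha$-recursive or satisfies $A\leq_\alpha B$.
\item[(3)] $A$ is \emph{regular} if $A\rest\xi\in L_\alpha$ for all $\xi<\alpha$.
\end{enumerate}
\end{definition}

The relation $\leq_\alpha$ is transitive. We let $\bC={}^{\alpha>}2\cap L_\alpha$, and we call its elements \emph{conditions}. We write $\lg(p)$ for the length of a sequence and $\trl$ for the initial segment relation. We write $\Sigma_1(A)$ for $\Sigma_1$ over $(L_\alpha,\in,A)$.

\begin{fact}\label{strings}
For regular $A,B\subseteq\alpha$ the following are equivalent.
\begin{enumerate}
\item[(1)] $B\leq_\alpha A$.
\item[(2)] There is an $\alpha$-r.e.\ set $\Psi\subseteq\bC\times\bC$ such that for $p\in\bC$ we have $p\trl B$ if and only if $(p,q)\in\Psi$ for some $q\trl A$.
\item[(3)] The set $\{p\in\bC:p\trl B\}$ is $\Sigma_1(A)$.
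\end{enumerate}
\end{fact}

Indeed, $\alpha$-finite subsets of $\alpha$ are bounded, and a $\Delta_0$ statement about elements of $L_\xi$ in $(L_\alpha,\in,A)$ depends only on $A\rest\xi$.

\subsection{Review of $\Sigma_1$-Hulls}

Let $\alpha>\omega$ be admissible. We use the following facts, see \cite[Chapter II]{Devlin}.

\begin{fact}\label{skolem}\hfill
\begin{enumerate}
\item[(1)] The map $\xi\mapsto L_\xi$ and the well-ordering $<_L$ are $\Sigma_1$ over $L_\alpha$ without parameters. Every relation that is $\Sigma_1$ without parameters is uniformised by a partial function that is $\Sigma_1$ without parameters.
\item[(2)] There is a partial function $h$ on $\omega\times L_\alpha$, $\Sigma_1$ without parameters, such that for each $z\in L_\alpha$ the set
\[H(z)=\{h(n,z): n<\omega,\ h(n,z)\text{ is defined}\}\]
satisfies $z\in H(z)\prec_{\Sigma_1}L_\alpha$.
\item[(3)] (Condensation) If $\xi$ is a limit ordinal and $N\prec_{\Sigma_1}L_\xi$, then the transitive collapse of $N$ is a level of $L$.
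\end{enumerate}
\end{fact}

We fix $h$. Every set that is $\Sigma_1$-definable from elements of $H(z)$ lies in $H(z)$. In particular $z'\in H(z)$ implies $H(z')\subseteq H(z)$.

\subsection{Generic Sets}

We fix a list $\seq{W_e}{e\in L_\alpha}$ of the $\alpha$-r.e.\ subsets of $\bC$ such that ``$p\in W_e$'' is given by a $\Sigma_1$ formula without parameters.

\begin{definition}\label{generic}
A condition $p$ \emph{decides} $e$ if $p$ has an initial segment in $W_e$ or has no extension in $W_e$. A regular set $B\subseteq\alpha$ is \emph{generic} if every $e\in L_\alpha$ is decided by some condition $p\trl B$.
\end{definition}

Suppose that a $\trl$-chain of conditions contains, for each $e$, a condition that decides $e$. Applying this to the sets $\{p:\lg(p)\geq\xi\}$, we see that its union has length $\alpha$. So the union is generic.

The next lemma is proved as for $\alpha=\omega$, compare \cite{Jockusch}.

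\begin{lemma}\label{notminimal}
If $B$ is generic, then there is $B_0\leq_\alpha B$ such that $B_0$ is not $\alpha$-recursive and $B\not\leq_\alpha B_0$.
\end{lemma}

\begin{proof}
Let $\ev(p)(\xi)=p(2\xi)$ for $2\xi<\lg(p)$, and let $B_0=\ev(B)$. Then $B_0$ is regular and $B_0\leq_\alpha B$. If $Y$ is $\alpha$-recursive, then $\{r\in\bC:\ev(r)\not\trl Y\}$ is $\alpha$-r.e.\ and dense. So it contains an initial segment of $B$, and $B_0\neq Y$.

Suppose that $\Psi$ witnesses $B\leq_\alpha B_0$ as in Fact~\ref{strings}(2). Let $W$ be the set of $r\in\bC$ for which there is $(p,q)\in\Psi$ with $q\trl\ev(r)$ and $p$ incompatible with $r$. No initial segment of $B$ is in $W$. Hence some $r_0\trl B$ has no extension in $W$. Take an odd $\eta\geq\lg(r_0)$, let $p=B\rest(\eta+1)$, and take $q\trl B_0$ with $(p,q)\in\Psi$. Choose $r\trl B$ with $\lg(r)>\eta$ and $q\trl\ev(r)$. Changing $r$ at $\eta$ gives an extension of $r_0$ in $W$, a contradiction.
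\end{proof}

Theorem~\ref{main2} follows from Theorem~\ref{main1} and this lemma. If $B\leq_\alpha A$ is generic, then $B_0\leq_\alpha A$, the set $B_0$ is not $\alpha$-recursive, and $A\not\leq_\alpha B_0$.

\subsection{The Hypotheses on $\alpha$}

From here to the end of Section~\ref{S5}, $\alpha$ is as in Theorem~\ref{main1} and $\theta=\cf(\alpha)$. Since $\alpha$ is not $\Sigma_2$-admissible, $\theta<\alpha$. So $\alpha$ is an uncountable limit cardinal.

\begin{fact}\label{closure}\hfill
\begin{enumerate}
\item[(1)] Every subset of an $\alpha$-finite set is $\alpha$-finite. Hence every subset of $\alpha$ is regular, every $\theta$-sequence of elements of one $\alpha$-finite set is $\alpha$-finite, and every sequence of fewer than $\theta$ many $\alpha$-finite sets is $\alpha$-finite.
\item[(2)] The set ${}^\theta\omega$ is $\alpha$-finite.
\item[(3)] Let $\kappa<\alpha$ be an uncountable cardinal and $\kappa\leq t<\alpha$. Then ${}^{\kappa>}2\subseteq L_\kappa$, and a $\Sigma_1$ statement about elements of $L_\kappa$ has the same truth value in $L_\kappa$, $L_t$ and $L_\alpha$.
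\end{enumerate}
\end{fact}

\begin{proof}
If $\kappa$ is an uncountable cardinal, then $L_\kappa$ is the set of sets that are hereditarily of size less than $\kappa$ in $L$, and $L_\kappa\prec_{\Sigma_1}L$. Now use that bounded subsets of $\alpha$ are constructible, that $L$ satisfies {\sf GCH}, and that $\theta^+<\alpha$.
\end{proof}

\begin{lemma}\label{approx}
There are a sequence $\seq{y_k}{k<\theta}$ that is unbounded in $\alpha$ and an $\alpha$-recursive function $y\colon\theta\times\alpha\to\alpha$ such that for each $k<\theta$ we have $y(k,t)=y_k$ for all sufficiently large $t<\alpha$.
\end{lemma}

\begin{proof}
Let $f\colon\gamma\to\alpha$ be cofinal and $\Sigma_2$, where $\gamma<\alpha$. By Fact~\ref{closure}(1) we may compose $f$ with a suitable $\theta$-sequence in $\gamma$, and so assume that $\gamma=\theta$. Let $\psi$ be a $\Pi_1$ formula such that $f(k)=v$ if and only if $L_\alpha\models\exists w\,\psi(k,v,w)$.

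Let $y_k$ be least such that $L_\alpha\models\psi(k,v,w)$ for some $v,w\in L_{y_k}$. Then $y_k>f(k)$. Let $y(k,t)$ be the least $\beta\leq t$ such that $L_t\models\psi(k,v,w)$ for some $v,w\in L_\beta$. If there is no such $\beta$, or if $k$ and the parameters of $\psi$ are not all in $L_t$, let $y(k,t)=t$. By Fact~\ref{closure}(3), $y(k,t)=y_k$ for all large $t$.
\end{proof}

\section{The Case of an Inadmissible Oracle}\label{S3}

An oracle that destroys admissibility can look far enough ahead to answer $\Sigma_1$ questions. This is a standard observation, and it makes the first case of Theorem~\ref{main1} easy.

\begin{lemma}\label{inadmissible}
If $(L_\alpha,\in,A)$ is not admissible, then there is a generic $B\leq_\alpha A$.
\end{lemma}

\begin{proof}
Since $A$ is regular, it is $\Delta_0$-collection that fails. So there are $a\in L_\alpha$ and a $\Delta_0$ formula $\varphi(z,u)$ of $(L_\alpha,\in,A)$ such that each $z\in a$ has a witness $u$, while no $L_\beta$, $\beta<\alpha$, contains witnesses for all $z\in a$. The function that sends $z$ to the least $\beta$ with a witness in $L_\beta$ is $\Sigma_1(A)$. Composing it with a suitable $\theta$-sequence in $a$, we get a cofinal $\Sigma_1(A)$ function $g\colon\theta\to\alpha$. The map $k\mapsto g\rest(k+1)$ is also $\Sigma_1(A)$, since fewer than $\theta$ many witnesses can be collected in one $\alpha$-finite set.

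By induction on $k<\theta$, let $p_k$ be the $<_L$-least condition such that
\begin{enumerate}
\item[$(\ast)_k$] $p_k$ extends $\bigcup_{l<k}p_l$ and decides every $e\in L_{g(k)}$.
\end{enumerate}
To see that $p_k$ exists, take a regular uncountable $\kappa<\alpha$ above $g(k)$ and above the length of $\bigcup_{l<k}p_l$. By Fact~\ref{closure}(3), each element of ${}^{\kappa>}2$ has an extension in ${}^{\kappa>}2$ that decides a given $e\in L_{g(k)}$. We treat these fewer than $\kappa$ many $e$ one after the other and take unions at limits. The set $B=\bigcup_{k<\theta}p_k$ is generic.

For each $k$, choose an uncountable cardinal $\kappa_k<\alpha$ such that $g\rest(k+1)$ and $\seq{p_l}{l\leq k}$ lie in $L_{\kappa_k}$, and choose $u(k)<\theta$ with $g(u(k))\geq\kappa_k$. The function $u$ is $\alpha$-finite. By Fact~\ref{closure}(3), the induction up to $k$ gives the same result if we consider only conditions in $L_{g(u(k))}$ and evaluate ``decides'' in $L_{g(u(k))}$. So $p_k$ is obtained $\alpha$-recursively from $g\rest(k+1)$ and $g(u(k))$. Hence $k\mapsto p_k$ is $\Sigma_1(A)$, and $B\leq_\alpha A$ by Fact~\ref{strings}.
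\end{proof}

\section{Definable Ultrafilters and a Selection Lemma}\label{S4}

Suppose that a set $i$ is unknown, and that we are told, for each of the countably many $C\in H(m)$, whether $i\in C$. In general these answers are far from determining $i$. We show that they do determine $i$ if they are given by a $\Sigma_1$ formula in $m$.

\begin{lemma}\label{hull}
Let $m,i\in L_\alpha$ and assume:
\begin{enumerate}
\item[(a)] $i$ is an element of some element of $H(m)$;
\item[(b)] there is a $\Sigma_1$ formula $\psi$ without parameters such that for all $C\in H(m)$ we have $i\in C$ if and only if $L_\alpha\models\psi(C,m)$.
\end{enumerate}
Then $i\in H(m)$.
\end{lemma}

\begin{proof}
Let $H=H(m)$ and
\[N=\{f(i): f\in H\text{ is a function and }i\in\dom(f)\}.\]
Let $\Xi$ be the set of limit ordinals $\xi\in H$ with $i\in L_\xi$. By (a), every element of $H$ lies in $L_\xi$ for some $\xi\in\Xi$. So the same is true for every element of $N$. The constant functions and the identity on such an $L_\xi$ show that $H\cup\{i\}\subseteq N$. We shall prove that $N=H$.

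\smallskip
{\bf Step 1.} The collapse of $N$ is a level of $L$, and $H\prec_{\Sigma_1}N$.

For $\xi\in\Xi$ we have $N\cap L_\xi\prec L_\xi$. To check the Tarski--Vaught criterion, let $L_\xi\models\exists x\,\varphi(x,f_1(i),\dots,f_n(i))$ with $f_1,\dots,f_n\in H$. For $z\in L_\xi$ let $f(z)$ be the $<_L$-least $x$ with $L_\xi\models\varphi(x,f_1(z),\dots,f_n(z))$, provided that the $f_j(z)$ are defined and in $L_\xi$ and that there is such an $x$. The function $f$ is $\Sigma_1$-definable from $\xi,f_1,\dots,f_n$. So $f\in H$, and $f(i)$ is a witness in $N\cap L_\xi$.

The set $N$ is the increasing union of the sets $N\cap L_\xi$, $\xi\in\Xi$, and each of them is an $\in$-initial part of $N$. By condensation, the transitive collapse of $N$ is some $L_{\gamma'}$. It also follows that $\Delta_0$ formulas are absolute between $N$ and $L_\alpha$. As $H\prec_{\Sigma_1}L_\alpha$, we get $H\prec_{\Sigma_1}N$. Let $L_\gamma$ be the collapse of $H$. Since $H\subseteq N$, we have $\gamma\leq\gamma'$.

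\smallskip
{\bf Step 2.} $\gamma'=\gamma$.

Let $d$ be the set of $n<\omega$ such that $f=h(n,m)$ is defined and is a function, $i\in\dom(f)$, and $n\in f(i)$. Then $\omega\setminus d\notin N$. Otherwise $\omega\setminus d=f(i)$ for some $f=h(n,m)$, and then $n\in d$ if and only if $n\notin d$. The collapse of $N$ fixes $\omega$ and the subsets of $\omega$ in $N$, and it sends no other set to a subset of $\omega$. So $\omega\setminus d\notin L_{\gamma'}$.

By (b), $n\in d$ if and only if the following holds in $H$:
\[
\exists f\,\exists C\,\bigl(f=h(n,m)\text{ is a function}\wedge C=\{z\in\dom(f):n\in f(z)\}\wedge\psi(C,m)\bigr).
\]
So $\omega\setminus d$ is definable over $L_\gamma$ and belongs to $L_{\gamma+1}$. Hence $\gamma'\leq\gamma$.

\smallskip
{\bf Step 3.} $N=H$.

By Step 2 there is an isomorphism $\iota\colon N\to H$. By Step 1, the map $j=\iota\rest H$ is a $\Sigma_1$-elementary embedding of $H$ into $H$. Let $c$ be the $<_L$-least element of $H$ with $m\in H(c)$. Then $H(c)=H$, and $H$ satisfies the $\Pi_1$ statement
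\begin{equation}\label{least}
\forall z\,\forall n\,\neg\bigl(z<_Lc\wedge h(n,z)=c\bigr),
\end{equation}
because $c\in H(z)$ implies $m\in H(z)$. So \eqref{least} holds in $H$ with $j(c)$ in place of $c$. Since $j(c)\in H=H(c)$, this excludes $c<_Lj(c)$. On the other hand $c\leq_Lj(c)$, since $j$ preserves the well-ordering $<_L$. Thus $j(c)=c$.

It follows that $j$ fixes each $h(n,c)$, so $j$ is the identity on $H$. The injective map $\iota\colon N\to H$ therefore already takes all its values on $H$. Hence $N=H$.
\end{proof}

We now introduce the index set of our tree of conditions. Let
\[O=2\times\omega\times2,\qquad X={}^\theta O.\]
The elements of $O$ are called \emph{labels}, and the elements of $X$ are called \emph{branches}. The set $X$ is $\alpha$-finite by Fact~\ref{closure}(2).

\begin{definition}\label{board}\hfill
\begin{enumerate}
\item[(1)] A \emph{board} is an $\alpha$-finite tuple $m=(k,b,P,\bar q)$ with the following properties:
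\begin{enumerate}
\item[(a)] $k<\theta$ and $b<2$;
\item[(b)] $\bar q=\seq{q_\varrho}{\varrho\in\dom(\bar q)}$ is a family of conditions, and its domain consists of branches $\varrho$ with $\varrho(k)\in\{b\}\times\omega\times2$;
\item[(c)] $P\subseteq\dom(\bar q)\times L_\alpha$.
\end{enumerate}
\item[(2)] A \emph{move} on $m$ is a triple $(\varrho,e,p)$ with $(\varrho,e)\in P$ and $q_\varrho\trl p\in W_e$. Its \emph{label} is $\varrho(k)$. Being a move on $m$ is expressed by a $\Sigma_1$ formula without parameters. A move is \emph{visible at $t$} if it and $m$ lie in $L_t$ and satisfy this formula in $L_t$.
\item[(3)] Let $i\in L_\alpha$. A label is \emph{true for $(m,i)$} if it has the form $(b,n,\eps)$, where $b$ is the second entry of $m$, $h(n,m)$ is defined, and
\[\eps=1\ \leftrightarrow\ i\in h(n,m).\]
It is \emph{confirmed at $t$} if, in addition, $L_t$ satisfies that $h(n,m)$ is defined.
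\item[(4)] $\Gamma(m,z)$ says that for some $n$ we have $h(n,m)=\{z\}$ and there is a move on $m$ with label $(b,n,1)$. This is $\Sigma_1$ without parameters. We fix a partial $\Sigma_1$ function $m\mapsto\guess(m)$ that uniformises $\Gamma$.
\end{enumerate}
\end{definition}

Note that $\guess(m)$ depends neither on $i$ nor on an oracle.

\begin{lemma}[Selection Lemma]\label{selection}
Let $m$ be a board and $m,i\in L_t$, where $t<\alpha$. Assume:
\begin{enumerate}
\item[(a)] no move on $m$ is visible at $t$;
\item[(b)] the label of every move on $m$ is true for $(m,i)$.
\end{enumerate}
Then $\guess(m)=i$, or there is a true label that is not the label of any move on $m$.
\end{lemma}

\begin{proof}
Suppose that every true label is the label of a move. Since $\emptyset\in H(m)$, there is a true label, and hence there is a move. Let $t'$ be least such that some move on $m$ is visible at $t'$. Then $t'$ is $\Sigma_1$-definable from $m$, and $t'>t$ by (a). So $i\in L_{t'}\in H(m)$.

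For $C\in H(m)$ we have
\begin{equation}\label{verdict}
i\in C\ \leftrightarrow\ \exists n\,\bigl(h(n,m)=C\wedge\text{some move on $m$ has label }(b,n,1)\bigr).
\end{equation}
The forward direction holds by our supposition, and the backward direction holds by (b). The right-hand side is $\Sigma_1$ in $C$ and $m$. So Lemma~\ref{hull} gives $i\in H(m)$, and thus $\{i\}\in H(m)$. By \eqref{verdict}, $\Gamma(m,i)$ holds, and so $z=\guess(m)$ is defined. From $\Gamma(m,z)$ and \eqref{verdict} we get $i\in\{z\}$.
\end{proof}

\section{The Case of an Admissible Oracle}\label{S5}

In this section $A\subseteq\alpha$ is not $\alpha$-recursive and $(L_\alpha,\in,A)$ is admissible. Recursively in $A$, we build an increasing sequence of conditions for each branch $\varrho\in X$. Afterwards we find one branch whose sequence has a generic union.

We first describe the idea. The ordinals $k<\theta$ are called \emph{levels}. Level $k$ looks for a label $o$ such that the relevant conditions with $\varrho(k)=o$ decide all $e\in L_{y_k}$. It has to release these branches to the later levels, although it can never be sure that it has found such a label. So it sets up a board, chooses a secret $i$ that contains an initial segment of $A$, releases the true labels, and keeps the other labels frozen.

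A move with a frozen label can be carried out, and this happens only boundedly often. A move with a released label may come too late to be carried out, but it betrays one bit of information about the secret. By the selection lemma, either a good label is released or the whole secret is betrayed. The latter cannot go on forever, since $A$ is not $\alpha$-recursive. The two values of $b$ are used in turn, so that each board can be reconstructed from the earlier secrets.

\subsection{The Tree of Conditions}

The construction has steps $\xi<\alpha$.

\begin{enumerate}
\item[$(\circledast)_1$] The \emph{state before step $\xi$} consists of
\begin{enumerate}
\item[(a)] a family $\bar p^{\,\xi}=\seq{p^\xi_\varrho}{\varrho\in X}$ of conditions;
\item[(b)] for each level $k$ a set $D^\xi_k$ of pairs $(\varrho,e)$;
\item[(c)] for some of the levels one \emph{open round} each. An open round consists of a board $m$, a \emph{secret} $i\in L_\alpha$, a \emph{bound} $\beta<\alpha$, and a set $R\subseteq O$ of \emph{released labels}.
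\end{enumerate}
\item[$(\circledast)_2$] Before step $0$, all conditions and all sets $D_k$ are empty, and no round is open. Before a limit step $\xi$, we take unions in (a) and (b). A round is then open if it was opened before $\xi$ and has not been closed, and its set $R$ is the union of the earlier values.
\item[$(\circledast)_3$] $t_\xi$ is the least limit ordinal $t$ such that the sequence of the states before the steps $\zeta\leq\xi$ is an element of $L_t$. So $t_\xi>\xi$.
\end{enumerate}

A level $k$ \emph{needs attention} at step $\xi$ if one of the five cases below applies to it. If no level needs attention, the state stays as it is. Otherwise the least level $k$ that needs attention \emph{acts} according to the first case that applies, and the open rounds of all levels $k'>k$ are closed. Everything not mentioned is left unchanged. In Cases 2 to 5, $(m,i,\beta,R)$ is the open round of level $k$.

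\smallskip
{\bf Case 1.} Level $k$ has no open round.

We open one. Let $r$ be the order type of the set of earlier steps at which level $k$ opened a round, and let $b<2$ be the parity of the ordinal $r$. As the levels $l<k$ do not need attention, each of them has an open round. Let $R_l$ be its set of released labels. We put
\begin{equation}\label{Z}
\begin{split}
Z&=\{\varrho\in X:(\forall l<k)\ \varrho(l)\in R_l\},\\
Z^b&=\{\varrho\in Z:\varrho(k)\in\{b\}\times\omega\times2\}.
\end{split}
\end{equation}
The new round has $\beta=y(k,t_\xi)$, $R=\emptyset$, and
\[
m=\bigl(k,\ b,\ (Z^b\times L_\beta)\setminus D^\xi_k,\ \bar p^{\,\xi}\rest Z^b\bigr),\qquad i=(\bar p^{\,\xi},A\rest\xi).
\]

{\bf Case 2.} $y(k,t_\xi)\neq\beta$.

We close the round.

\smallskip
{\bf Case 3.} Some move on $m$ whose label is not in $R$ is visible at $t_\xi$.

Let $(\varrho,e,p)$ be the $<_L$-least such move. We let $p^{\xi+1}_\varrho=p$ and $D^{\xi+1}_k=D^\xi_k\cup\{(\varrho,e)\}$, and we close the round.

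\smallskip
{\bf Case 4.} $L_{t_\xi}\models\guess(m)=i$.

We close the round.

\smallskip
{\bf Case 5.} Some label outside $R$ is true for $(m,i)$ and confirmed at $t_\xi$.

We add all such labels to $R$.

\smallskip
Each state is given by a $\Sigma_1(A)$ function of the sequence of the earlier states. Since $(L_\alpha,\in,A)$ is admissible, the sequence of all states is $\Sigma_1(A)$ and its proper initial segments are $\alpha$-finite. The next lemma is proved along with the construction. Its part (3) shows that the unions in $(\circledast)_2$ are conditions.

\begin{lemma}\label{invariants}\hfill
\begin{enumerate}
\item[(1)] While a round of level $k$ is open, each level $l<k$ has an open round. This round and its set of released labels are the same as when the round of level $k$ was opened.
\item[(2)] If level $k'$ changes $p_\varrho$ at step $\xi$ and $k<k'$, then $\varrho(k)$ is a released label of the round of level $k$ that is open before step $\xi$.
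\item[(3)] For each $\varrho$, the conditions $p^\xi_\varrho$ are $\trl$-increasing in $\xi$. If $(\varrho,e)\in D^\xi_k$, then $p^\xi_\varrho$ has an initial segment in $W_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The levels $l<k$ have open rounds when the round of level $k$ is opened. A round of level $l$ is changed or closed only by an action of a level $\leq l$. Such an action closes the round of level $k$.

(2) The change is made in Case 3. So $\varrho$ belongs to the set $Z$ that was formed when the round of level $k'$ was opened. Now use (1).

(3) Suppose that level $k$ carries out the move $(\varrho,e,p)$ at step $\xi$, in a round that was opened at step $\zeta$. Then $p^\zeta_\varrho\trl p$. Between $\zeta$ and $\xi$ no level $\leq k$ has changed a condition, since this would have closed the round. The set $R$ only grows during a round, and $\varrho(k)\notin R$ at step $\xi$. So by (2) no level above $k$ has changed $p_\varrho$ in between. Hence $p^\xi_\varrho=p^\zeta_\varrho\trl p$. The second assertion follows, as $p\in W_e$.
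\end{proof}

\begin{lemma}\label{quiet}
Each level acts at boundedly many steps only. So each level has a round that is never closed.
\end{lemma}

\begin{proof}
We use induction on $k<\theta$. Since $k<\cf(\alpha)$, there is $\zeta_0<\alpha$ such that for all $\xi\geq\zeta_0$ no level below $k$ acts at step $\xi$ and $y(k,t_\xi)=y_k$. From $\zeta_0$ on, no level below $k$ needs attention, and so level $k$ acts whenever it needs attention. All rounds of level $k$ that are opened from $\zeta_0$ on have the bound $y_k$ and the same set $Z$ in \eqref{Z}. None of them is closed by Case 2.

\smallskip
{\bf Step 1.} Level $k$ uses Case 3 boundedly often.

Let $S$ be the set of pairs that are put into $D_k$ by rounds opened from $\zeta_0$ on. Then $S\subseteq X\times L_{y_k}$, so $S$ is $\alpha$-finite by Fact~\ref{closure}(1). No pair is put into $D_k$ twice, because the boards omit the pairs that are already in $D_k$. The function that sends a pair in $S$ to the step at which it enters $D_k$ is $\Sigma_1(A)$. By admissibility its range is bounded.

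So there is $\zeta_1\geq\zeta_0$ such that from $\zeta_1$ on level $k$ uses neither Case 2 nor Case 3. From then on $D^\xi_k$ has a constant value $D$.

\smallskip
{\bf Step 2.} Level $k$ uses Case 1 boundedly often.

Suppose not. By admissibility, the steps at which level $k$ opens a round have order type $\alpha$. Let $\seq{\xi_r}{r<\alpha}$ enumerate them increasingly. Let $m_r$ and $i_r=(\bar p^{\,\xi_r},A\rest\xi_r)$ be the board and the secret of the round opened at $\xi_r$, and let $b_r$ be the parity of $r$. Fix $r_0$ with $\xi_{r_0}\geq\zeta_1$. Each round with number $r\geq r_0$ is eventually closed, and only Case 4 can close it. Therefore
\begin{equation}\label{rec1}
i_r=\guess(m_r)\qquad\text{for }r\geq r_0.
\end{equation}
We claim that
\begin{equation}\label{frozen}
p^{\xi_r}_\varrho=\bigcup\{p^{\xi_s}_\varrho:r_0\leq s<r\}\qquad\text{for }r>r_0\text{ and }\varrho\in Z^{b_r}.
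\end{equation}
First let $r=s+1$. At the steps in $[\xi_s,\xi_r)$, conditions are changed only by levels above $k$. By Lemma~\ref{invariants}(2), such a change concerns a branch $\varrho$ for which $\varrho(k)$ is released in round $s$. Then the first entry of $\varrho(k)$ is $b_s$, and $b_s\neq b_r$. So $p^{\xi_r}_\varrho=p^{\xi_s}_\varrho$ for $\varrho\in Z^{b_r}$.

Now let $r$ be a limit and $\eta=\sup_{s<r}\xi_s$. All rounds with numbers $s<r$ are closed before step $\eta$. So level $k$ opens a round at step $\eta$. Hence $\xi_r=\eta$, and \eqref{frozen} follows from $(\circledast)_2$ and Lemma~\ref{invariants}(3).

By \eqref{frozen}, for $r>r_0$,
\begin{equation}\label{rec2}
m_r=\Bigl(k,\ b_r,\ (Z^{b_r}\times L_{y_k})\setminus D,\ \Bigl\la\bigcup_{r_0\leq s<r}p^{\xi_s}_\varrho:\varrho\in Z^{b_r}\Bigr\ra\Bigr).
\end{equation}
The family $\bar p^{\,\xi_s}$ is the first entry of $i_s$. So \eqref{rec1} and \eqref{rec2} give $i_r$ as a partial function of $\seq{i_s}{r_0\leq s<r}$ that is $\Sigma_1$ over $L_\alpha$ in the $\alpha$-finite parameters $k$, $Z$, $y_k$, $D$, $r_0$. The oracle $A$ does not occur in this recursion.

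Consider the $\alpha$-finite sequences on intervals $[r_0,r)$ that start with $i_{r_0}$ and obey this recursion. They form an $\alpha$-r.e.\ set, and they are exactly the non-empty proper initial segments of $\seq{i_r}{r_0\leq r<\alpha}$. Hence $\{A\rest\xi_r:r_0\leq r<\alpha\}$ is $\alpha$-r.e. Since the $\xi_r$ are cofinal in $\alpha$, the set $A$ is $\alpha$-recursive. This contradicts our assumption.

\smallskip
{\bf Step 3.} The last round.

From $\zeta_0$ on, level $k$ opens a round whenever it has none. So by Step 2 it has a round that is never closed. Let $m$ be its board. After opening this round, level $k$ can act only by Case 5. Let $\kappa<\alpha$ be an uncountable cardinal with $m\in L_\kappa$. By Fact~\ref{closure}(3), every true label is confirmed at every $t\geq\kappa$. So in this round Case 5 is used at most once at a step $\xi\geq\kappa$.
\end{proof}

\subsection{Choosing the Branch}

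\begin{proof}[Proof of Theorem~\ref{main1}]
By Lemma~\ref{inadmissible} we may assume that $A$ is as in this section. For $k<\theta$ consider the round of level $k$ that is never closed. Let $\zeta(k)$ be the step at which it is opened, let $m(k)$ be its board and $i(k)$ its secret, and let $R(k)$ be the final value of its set of released labels.

After step $\zeta(k)$ no level below $k$ acts, so none of them needs attention. Hence Cases 2, 3 and 4 never apply to level $k$ after step $\zeta(k)$, and Case 5 is carried out whenever it applies. This has the following consequences.
\begin{enumerate}
\item[$(\odot)$]
\begin{enumerate}
\item[(a)] The bound of the round is $y_k$, by Case 2.
\item[(b)] $R(k)$ is the set of all labels that are true for $(m(k),i(k))$, by Case 5.
\item[(c)] $m(k),i(k)\in L_{t_{\zeta(k)+1}}$, and no move on $m(k)$ is visible at $t_{\zeta(k)+1}$. This follows from $(\circledast)_3$ and Case 3, since no label is released before step $\zeta(k)+1$.
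\item[(d)] The label of every move on $m(k)$ lies in $R(k)$. This follows from Case 3, since every move is eventually visible.
\item[(e)] $\guess(m(k))$ is undefined or different from $i(k)$, by Case 4.
\end{enumerate}
\end{enumerate}
By Lemma~\ref{selection} and $(\odot)$(b)--(e), there is $o_k\in R(k)$ that is not the label of any move on $m(k)$. Let
\[\varrho=\seq{o_k}{k<\theta}\in X,\qquad B=\bigcup_{\xi<\alpha}p^\xi_\varrho.\]

We show that $B$ is generic. Let $e\in L_\alpha$, and choose $k$ with $e\in L_{y_k}$. Write $m(k)=(k,b,P,\bar q)$. By Lemma~\ref{invariants}(1), the sets $R_l$ that were used in \eqref{Z} at step $\zeta(k)$ are the sets $R(l)$, $l<k$. The first entry of $o_k$ is $b$. So $\varrho\in Z^b$ and $q_\varrho=p^{\zeta(k)}_\varrho$.

If $(\varrho,e)\in D^{\zeta(k)}_k$, then $q_\varrho$ has an initial segment in $W_e$ by Lemma~\ref{invariants}(3). Otherwise $(\varrho,e)\in P$ by $(\odot)$(a). Then $q_\varrho$ has no extension $p\in W_e$, since $(\varrho,e,p)$ would be a move with label $o_k$. In both cases $q_\varrho$ decides $e$. So $B$ has length $\alpha$ and is generic.

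Finally, the branch $\varrho$ is $\alpha$-finite. So the set
\[\{p\in\bC:p\trl B\}=\{p\in\bC:(\exists\xi<\alpha)\ p\trl p^\xi_\varrho\}\]
is $\Sigma_1(A)$, with $\varrho$ as an additional parameter. By Fact~\ref{strings}, $B\leq_\alpha A$.
\end{proof}

With this, Theorem~\ref{main2} and Corollary~\ref{cor1} are proved as well.

\begin{remark}
The construction does not depend on the branch that is chosen at the end, so there is no circularity in using $\varrho$ as a parameter. It is essential that the number of labels does not grow with $k$. A sequence of choices from sets of increasing size could be cofinal in $\alpha$, and then it would not be $\alpha$-finite. Lemma~\ref{hull} is the reason why countably many labels suffice, however large the boards and the secrets are.
\end{remark}

\section{Miller Forcing with Splitting at Both Parities}\label{S6}

Now we drop the hypotheses on $\alpha$ and prove Theorem~\ref{main3}. We add a minimal real that splits every infinite constructible subset of $\omega$. For such a real, the $\alpha$-finite questions in Definition~\ref{reducibility} reduce to finite ones.

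\begin{definition}\label{Q}
We define $\bQ$ in $L$.
\begin{enumerate}
\item[(A)] $T\in\bQ$ if $T\subseteq{}^{\omega>}\omega$ is a non-empty tree and for all $s\in T$ and $\eps<2$ there is $t\in T$ such that $s\trl t$, $\lg(t)\equiv\eps\pmod 2$, and $t$ has infinitely many immediate successors in $T$.
\item[(B)] Subtrees are stronger conditions. For $s\in T$, the tree $T^{\la s\ra}$ consists of the nodes of $T$ that are comparable with $s$.
\item[(C)] For $s\in{}^{\omega>}\omega$, let $c(s)\in{}^{\omega>}2$ consist of $s(0)+1$ zeros, followed by $s(1)+1$ ones, followed by $s(2)+1$ zeros, and so on.
\end{enumerate}
\end{definition}

In $L$ the forcing $\bQ$ has at most $\omega_2$ dense subsets. So a generic filter exists if $\omega_2^L$ is countable.

Let $\bG$ be $\bQ$-generic over $L$. For each $n$, the trees with just one node of length $n$ are dense. So there is a unique $a\in{}^\omega\omega$ that is a branch of every $T\in\bG$. Let $A\subseteq\omega$ be the set with characteristic function $\bigcup_nc(a\rest n)$.

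\begin{lemma}\label{splitting}
$A$ is not constant on any infinite $K\subseteq\omega$ with $K\in L$. In particular $A\notin L$.
\end{lemma}

\begin{proof}
Let $T\in\bQ$ and $v<2$. Take $t\in T$ with infinitely many immediate successors and $\lg(t)\equiv v\pmod2$. Take $n\in K$ with $n\geq\lg(c(t))$, and then an immediate successor $t'\in T$ of $t$ with $\lg(c(t'))>n$. The condition $T^{\la t'\ra}$ forces $A(n)=v$. By density, $A$ takes both values on $K$.
\end{proof}

\begin{lemma}\label{trichotomy}
We work in $L$. Let $\alpha\geq\omega_1$ be admissible. Let $W\subseteq{}^{\omega>}\omega\times\alpha\times2$ be $\alpha$-r.e.\ and closed under extending the first entry. Then the trees $T\in\bQ$ with one of the following properties are dense.
\begin{enumerate}
\item[(a)] For some $\xi<\alpha$ there is no $(s,\xi,v)\in W$ with $s\in T$.
\item[(b)] There are no $\xi<\alpha$ and $s,s'\in T$ with $(s,\xi,0),(s',\xi,1)\in W$.
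\item[(c)] There is an $\alpha$-finite family $\seq{t_u,\xi_{u,j},v_{u,j}}{u\in{}^{\omega>}\omega,\ j<\omega}$ such that $T$ is the set of initial segments of the $t_u$, and for each $u$:
\begin{itemize}
\item the nodes $t_{u\concat\la j\ra}$, $j<\omega$, extend pairwise distinct immediate successors of $t_u$;
\item $(t_{u\concat\la j\ra},\xi_{u,j},1-v_{u,j})\in W$ for all $j$;
\item $(t_{u\concat\la l\ra},\xi_{u,j},v_{u,j})\in W$ for all $j<l$.
\end{itemize}
\end{enumerate}
\end{lemma}

\begin{proof}
We say that $s$ \emph{gives $\xi$ the value $v$} if $(s,\xi,v)\in W$. Let $S\in\bQ$, and suppose that no $S^{\la s\ra}$ has property (a) or (b). Then every $s\in S$ has, for every $\xi$, an extension in $S$ that gives $\xi$ a value. Moreover, every $s\in S$ has two extensions in $S$ that give some $\xi$ different values.

By induction on $\lg(u)$ we choose $t_u\in S$ with infinitely many immediate successors in $S$ and with $\lg(t_u)\equiv\lg(u)\pmod2$. The choice of $t_\emptyset$ is otherwise arbitrary. Given $t_u$, let $M_0=\{n:t_u\concat\la n\ra\in S\}$, and let $s_{0,n}=t_u\concat\la n\ra$ for $n\in M_0$.

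Suppose that an infinite set $M_j$ and nodes $s_{j,n}\in S$, $n\in M_j$, are given. Let $n_j=\min(M_j)$. Choose $\xi_{u,j}$ such that extensions of $s_{j,n_j}$ in $S$ give it both values. For $n\in M_j\setminus\{n_j\}$ extend $s_{j,n}$ to a node $s_{j+1,n}\in S$ that gives $\xi_{u,j}$ a value. Let $M_{j+1}\subseteq M_j\setminus\{n_j\}$ be an infinite set on which the same value $v_{u,j}$ is given. Let $t_{u\concat\la j\ra}\in S$ be an extension of $s_{j,n_j}$ that gives $\xi_{u,j}$ the value $1-v_{u,j}$, has infinitely many immediate successors, and has length of the required parity.

The tree $T$ generated by the $t_u$ is a condition contained in $S$, and the three bullet points hold. It remains to make the family $\alpha$-finite. The family of the $t_u$ and $v_{u,j}$ is hereditarily countable, so it lies in $L_{\omega_1}\subseteq L_\alpha$. With this family as a parameter, the last two bullet points are a $\Sigma_1$ demand on $\xi_{u,j}$, since $\alpha$ is admissible. By $\Sigma_1$-uniformisation and $\Sigma_1$-replacement, we can replace the $\xi_{u,j}$ by an $\alpha$-finite family that meets the same demands.
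\end{proof}

\begin{proof}[Proof of Theorem~\ref{main3}]
Let $\alpha\geq\omega_1^L$ be admissible, and regard $A$ as a subset of $\alpha$. Since $A\notin L$, it is not $\alpha$-recursive. Let $\Phi$ witness $B\leq_\alpha A$.

Let $W$ be the set of $(s,\xi,v)$ for which there is $(\{\xi\},v,J_0,J_1)\in\Phi$ such that $(J_0\cap\omega)\cup J_1\subseteq\lg(c(s))$, and $c(s)$ is $0$ on $J_0\cap\omega$ and $1$ on $J_1$. The set $W$ is $\alpha$-r.e., hence in $L$, and it is closed under extending the first entry. By Lemma~\ref{splitting}, an $\alpha$-finite set on which $A$ is constant has finite intersection with $\omega$. Therefore
\begin{equation}\label{reading}
B(\xi)=v\ \leftrightarrow\ (\exists s\trl a)\ (s,\xi,v)\in W.
\end{equation}
Take $T\in\bG$ as in Lemma~\ref{trichotomy}. Since $a$ is a branch of $T$, property (a) contradicts \eqref{reading}.

\smallskip
{\bf Case 1.} $T$ has property (b).

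Then $B(\xi)=v$ if and only if $(s,\xi,v)\in W$ for some $s\in T$. As $T$ is $\alpha$-finite, $B$ is $\alpha$-recursive.

\smallskip
{\bf Case 2.} $T$ has property (c).

We have $t_\emptyset\trl a$. If $t_u\trl a$, then there is exactly one $j$ with $t_{u\concat\la j\ra}\trl a$. By \eqref{reading} it is the least $j$ with $B(\xi_{u,j})\neq v_{u,j}$. So ``$t_u\trl a$'' is equivalent to a finite conjunction of statements $B(\xi)=v$, and this conjunction is found $\alpha$-recursively from $u$.

Let $K\subseteq\alpha$ be $\alpha$-finite. By Lemma~\ref{splitting}, $A$ is constantly $v$ on $K$ if and only if both of the following hold:
\begin{itemize}
\item $v=0$ or $K\subseteq\omega$;
\item there is $u$ such that $t_u\trl a$, $K\cap\omega\subseteq\lg(c(t_u))$, and $c(t_u)$ is constantly $v$ on $K\cap\omega$.
\end{itemize}
Hence $A\leq_\alpha B$.
\end{proof}

\begin{remark}
Reducibility between constructible sets is absolute. So Theorem~\ref{main2}, applied in $L$, shows in {\sf ZFC} that no constructible subset of $\aleph_\omega^L$ has minimal $\aleph_\omega^L$-degree. The set $A$ of this section avoids this obstruction because it is a bounded set outside $L$.
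\end{remark}

\begin{thebibliography}{99}

\bibitem{Chong} C.~T. Chong, \emph{Generic sets and minimal $\alpha$-degrees}, Trans. Amer. Math. Soc. 254 (1979), 157--169.

\bibitem{CF} C.~T. Chong and S.~D. Friedman, \emph{Ordinal recursion theory}, in: Handbook of Computability Theory, North-Holland, 1999. arXiv:math/9609203.

\bibitem{Devlin} K.~J. Devlin, \emph{Constructibility}, Perspectives in Mathematical Logic, Springer, 1984.

\bibitem{DJ} A.~Dodd and R.~Jensen, \emph{The core model}, Ann. Math. Logic 20 (1981), 43--75.

\bibitem{Friedman} S.~D. Friedman, \emph{Negative solutions to Post's problem, II}, Ann. of Math. 113 (1981), 25--43.

\bibitem{Jockusch} C.~G. Jockusch, Jr., \emph{Degrees of generic sets}, in: Recursion Theory: its Generalisations and Applications, London Math. Soc. Lecture Note Ser. 45, 1980, 110--139.

\bibitem{Kanamori} A.~Kanamori, \emph{Perfect-set forcing for uncountable cardinals}, Ann. Math. Logic 19 (1980), 97--114.

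\bibitem{Maass} W.~Maass, \emph{On minimal pairs and minimal degrees in higher recursion theory}, Arch. Math. Logik Grundlag. 18 (1976), 169--186.

\bibitem{MacIntyre} J.~M. MacIntyre, \emph{Minimal $\alpha$-recursion theoretic degrees}, J. Symbolic Logic 38 (1973), 18--28.

\bibitem{MS} H.~Mildenberger and S.~Shelah, \emph{Forcing diamond and applications to iterability}, arXiv:2504.08390v1, 2025.

\bibitem{Miller} A.~W. Miller, \emph{Rational perfect set forcing}, in: Axiomatic Set Theory, Contemp. Math. 31, Amer. Math. Soc., 1984, 143--159.

\bibitem{PR} D.~B. Posner and R.~W. Robinson, \emph{Degrees joining to $0'$}, J. Symbolic Logic 46 (1981), 714--722.

\bibitem{Sacks71} G.~E. Sacks, \emph{Forcing with perfect closed sets}, in: Axiomatic Set Theory, Proc. Sympos. Pure Math. XIII, Part I, Amer. Math. Soc., 1971, 331--355.

\bibitem{Sacks90} G.~E. Sacks, \emph{Higher Recursion Theory}, Perspectives in Mathematical Logic, Springer, 1990.

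\bibitem{Shore72} R.~A. Shore, \emph{Minimal $\alpha$-degrees}, Ann. Math. Logic 4 (1972), 393--414.

\bibitem{Shore75} R.~A. Shore, \emph{Splitting an $\alpha$-recursively enumerable set}, Trans. Amer. Math. Soc. 204 (1975), 65--77.

\bibitem{Spector} C.~Spector, \emph{On degrees of recursive unsolvability}, Ann. of Math. 64 (1956), 581--592.

\bibitem{Yang} S.~Yang, \emph{Prikry-type forcing and minimal $\alpha$-degree}, arXiv:1310.0891, 2013.

\end{thebibliography}

\end{document}
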